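\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf e}
\newcommand{\lap}{\triangle}

\begin{document}
\title[Sharp unique continuation]{The sharp range of singular coefficients for unique
continuation of higher order elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Lebesgue classes of lower order terms preserve unique continuation for
$\lap^m$. In dimension $n\ge3$, coefficients of order $j$ in $L^s$, $s>2$, are allowed if and
only if $2m-j\ge n/s$ and $3m-2j\ge (n-2)/s$. The positive result includes both endpoints and
holds for every smooth metric. It gives strong unique continuation when the first inequality is
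strict. The second condition is not predicted by scaling. For instance, unique continuation
fails for the bi-Laplacian with third order coefficients that lie in $L^s$ for every finite $s$.
\end{abstract}
\maketitle

\section{Introduction}

We ask how singular the lower order coefficients of a higher order elliptic equation can be
before unique continuation breaks down. Let $u\in H^{2m}_{loc}(\Omega)$ solve
\begin{equation}\label{goal}
\lap_g^m u+\sum_{|\alpha|\le 2m-1}V_\alpha(x)D^\alpha u=0\quad\text{in }\Omega .
\end{equation}
Here $\Omega\subset\R^n$ is open and connected, $n\ge2$, $m\ge1$, and $\lap_g$ is the
Laplace--Beltrami operator of a smooth metric. The coefficients
$V_\alpha\in L^{s_\alpha}_{loc}(\Omega)$ are complex valued.

The weak unique continuation property means that a solution vanishing on a nonempty open set is
trivial. The strong property means that a solution is trivial if it vanishes to infinite order
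at a point $x_0$, that is, if $\|u\|_{L^2(\B_r(x_0))}=O(r^d)$ for every $d$.

For $m=1$ the answer is given by scaling. Jerison and Kenig \cite{JK} proved the strong property
for $V_0\in L^{n/2}$, $n\ge3$. Wolff \cite{W92} proved the weak property for first order
coefficients in $L^n$. The strong property holds for such coefficients in $L^s$, $s>n$, by Koch
and Tataru \cite{KT01}, and fails in $L^n$ for $n\ge5$ by an example of Wolff \cite{W94}. Below
the exponents $n/2$ and $n$ even the weak property fails \cite{KN,KT02}. Quantitative versions
of the positive results are studied in \cite{DZ,D,CET,MZ}.

For $m\ge2$ the complex characteristics are multiple, and much less is known. Protter \cite{P}
obtained unique continuation for bounded coefficients of order at most $3m/2$. The examples of
Cohen \cite{C} and Pli\'s \cite{Pl} show that some restriction on the order is needed. The
papers \cite{CG,LB,L,CK} allow coefficients that blow up at one point. Potentials
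$V_0\in L^{n/2m}$ without derivative terms are treated in \cite{La,JKL}. The higher order
results of Wolff \cite{W92} and Wang \cite{Wa} allow singular derivative terms, but require
simple characteristics and so exclude $\lap^m$.

The starting point of this paper is the work of Zhu \cite{Z}. It bounds the vanishing order for
\eqref{goal} when $V_0\in L^s$, with $s>2n/3m$ in high dimensions, and the other coefficients
are bounded. See \cite{TWZ} for recent work on the bi-Laplacian with a potential. To our
knowledge, the correct integrability of the coefficients $V_\alpha$ with $|\alpha|\ge1$ has not
been known for any $m\ge2$.

Let $0\le j\le 2m-1$ and $2<s\le\infty$. We call the pair $(j,s)$ \emph{admissible} if
\begin{align}
2m-j&\ge \frac ns,\label{S}\\
3m-2j&\ge\frac{n-2}{s}.\label{K}
\end{align}
Condition \eqref{S} is the scaling condition. Our first result has two cases.

\begin{theorem}\label{pos}
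Assume that $(|\alpha|,s_\alpha)$ is admissible for every $\alpha$ with $V_\alpha\not\equiv0$.
Let $u\not\equiv0$ solve \eqref{goal} and let $x_0\in\Omega$.

I): For every $\gamma>0$ there is a constant $C$, depending on $u$, such that
\[
\|u\|_{L^2(\B_r(x_0))}\ge \exp(-Cr^{-\gamma})\quad\text{for all small }r .
\]
In particular, \eqref{goal} has the weak unique continuation property.

II): If the inequality \eqref{S} is strict for all these pairs, then $u$ does not vanish to
infinite order at $x_0$. Thus \eqref{goal} has the strong unique continuation property.
\end{theorem}

The second result shows that both conditions are necessary, already for the flat metric.

\begin{theorem}\label{neg}
Let $n\ge3$, $0\le j\le 2m-1$ and $2<s\le\infty$. If $(j,s)$ is not admissible, there are a
nontrivial $u\in C^\infty(\R^n)$ vanishing on a half-space and coefficients
$V_\alpha\in L^s_{loc}(\R^n)$ such that
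\[
\lap^m u+\sum_{|\alpha|=j}V_\alpha D^\alpha u=0\quad\text{in }\R^n .
\]
If $m$ is even and $j=3m/2$, one choice of $u$ and $V_\alpha$ serves for all $s<\infty$.
\end{theorem}

\begin{remark}
1. For $n\ge3$ and $j<3m/2$, the threshold in the range $s>2$ is therefore
\[
s=\max\Big\{\frac{n}{2m-j},\ \frac{n-2}{3m-2j}\Big\}.
\]
The second number is the larger one exactly when $j>m\frac{n+4}{n+2}$. Combining the $L^2$
Carleman estimate with the Sobolev embedding, as in \cite{Z}, leads to the exponent
$2n/(3m-2j)$ instead.

2. For $\lap^2$ with $n\ge3$, no finite $s$ is sufficient for the third order coefficients,
although scaling suggests $s=n$. In the plane every $s>2$ is sufficient. For $\lap^3$ with
$n\ge5$, the threshold for the fourth order coefficients is $n-2$ rather than $n/2$.

3. By Wolff's example \cite{W94}, the strict inequality in Case II cannot be dropped in general.
We do not treat $s\le2$, a range that \eqref{S} already excludes when $2m-j<n/2$. We also do not
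track the dependence of the vanishing order on the norms of the coefficients.
\end{remark}

The proof of Theorem \ref{pos} follows Wolff's strategy \cite{W92}. One tilts the Carleman
weight by a linear function until the weighted source concentrates on an ellipsoid where the
coefficients are small. The new ingredient is a Carleman estimate for $\lap_g^m$ on an arbitrary
ellipsoid, with the right dependence on its volume. It uses no restriction theorem. Conditions
\eqref{S} and \eqref{K} come from the two extreme lengths $\tau^{-1}$ and $\tau^{-1/2}$ in this
estimate, where $\tau$ is the Carleman parameter. The passage from Case I to Case II is the
two-step scheme of \cite{R,CG,L}.

The examples raise the frequency layer by layer, as in \cite{C,Pl,M}. When \eqref{S} fails we
use point singularities, an idea from \cite{KN,KT02}. When \eqref{K} fails we confine the large
values of the coefficients to thin neighborhoods of a sparse family of two-dimensional planes.
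Coefficients concentrating near planes also occur in \cite{W94}.

Section \ref{sec2} states the Carleman estimate and extends it to the full operator in
\eqref{goal}. Section \ref{sec3} contains its proof. In Section \ref{sec4} we derive a
three-ball inequality and Theorem \ref{pos}. Theorem \ref{neg} is proved in Section \ref{sec5}.
We write $D=-i\partial$ and $L=\lap_g$. The letters $c$ and $C$ denote positive constants that
may change from line to line.

\section{Carleman estimates}\label{sec2}

Fix $\beta>0$ and set
\[
\psi(x)=|x|^{-\beta},\qquad \mathcal K=\{\tfrac12\le|x|\le4\}.
\]
For an ellipsoid $E$ centered at the origin, $|E|$ is its volume and $|\cdot|_E$ is the norm
whose unit ball is $E$. The constants in the next theorem depend only on $n,m,s$ and $\beta$.

\begin{theorem}\label{carl}
There are positive constants $\eps_0,\delta_0,\tau_0,C$ with the following property. Let
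$\|g-I\|_{C^{4m}(\B_5)}\le\delta_0$, $\tau\ge\tau_0$, $|k|\le\eps_0\tau$ and
$\varphi=\tau\psi+k\cdot x$. Let $x_0\in\R^n$, and let $E$ be a centered ellipsoid containing
$\B_{1/(\eps_0\tau)}$. If $(|\alpha|,s)$ is admissible and $\frac1q=\frac12-\frac1s$, then
\begin{equation}\label{main}
\|e^{\varphi}D^\alpha U\|_{L^q(x_0+E)}\le C(\tau^n|E|)^{1/s}
\big\|e^{|x-x_0|_E}e^{\varphi}L^mU\big\|_{L^2}
\end{equation}
for every $U\in H^{2m}$ supported in $\mathcal K$. Moreover,
$\|e^\varphi U\|_{L^2}\le C\|e^\varphi L^mU\|_{L^2}$.
\end{theorem}

We prove Theorem \ref{carl} in the next section. To choose $k$ and $E$ we use the following
result of Wolff \cite[Lemma 1]{W92}; see also \cite[Lemma 2.1]{CET}. For a measure $\mu$, write
$d\mu_k=e^{k\cdot x}d\mu$ and let $\|\mu\|$ be its total mass.

\begin{lemma}[Wolff]\label{wolff}
Let $\mu\ne0$ be a finite positive measure of compact support in $\R^n$, and let $R>0$. There
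are vectors $k_i$ with $|k_i|\le R$ and pairwise disjoint convex sets $S_i$ such that
$\sum_i|S_i|^{-1}\ge cR^n$ and
\[
\mu_{k_i}\big(\R^n\setminus(1+T)S_i\big)\le\tfrac12e^{-cT}\|\mu_{k_i}\|
\quad\text{for all }T\ge0 .
\]
The dilation is about the barycenter of $S_i$, and $c$ depends only on $n$.
\end{lemma}

We need a version in which the set is not too thin.

\begin{lemma}\label{select}
Let $\mu$ and $R$ be as above, and let $\nu$ be a finite positive measure. There are a vector
$k$ with $|k|\le R$, a point $x_0$, a centered ellipsoid $E\supset\B_{1/R}$ and a function
$0\le w\le1$ supported in $x_0+E$ such that
\[
\int w\,d\mu_k\ge c\|\mu_k\|,\qquad \int e^{2|x-x_0|_E}d\mu_k\le C\|\mu_k\|,\qquad
\int w\,d\nu\le\frac{C\|\nu\|}{R^n|E|}.
\]
The constants depend only on $n$.
\end{lemma}

\begin{proof}
Let $\eta$ be the uniform probability density on $\B_{1/R}$. For $|k|\le R$, the measures
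$(\mu*\eta)_k$ and $\mu_k*\eta$ agree up to a factor between $e^{-1}$ and $e$. Apply Lemma
\ref{wolff} to $\mu*\eta$ and put $w_i=1_{S_i}*\eta$. Since $\sum w_i\le1$ and
$\sum|S_i|^{-1}\ge cR^n$, some index with $|S_i|<\infty$ satisfies
\[
\int w_i\,d\nu\le \frac{C\|\nu\|}{R^n|S_i|}.
\]
Fix this index and drop it from the notation.

Taking $T=0$ in Lemma \ref{wolff} gives $\int w\,d\mu_k=(\mu_k*\eta)(S)\ge c\|\mu_k\|$. In
particular $\sup w\ge c$. So the convex set $S$ fills a fixed fraction of a ball of radius
$1/R$, and hence contains a ball of radius $c/R$.

Let $x_0$ be the barycenter of $S$. By John's theorem there is a centered ellipsoid $E_0$ with
$S\subset x_0+E_0$ and $|E_0|\le C|S|$. It contains $\B_{c/R}$. Take $E=C_1E_0$ with
$C_1=C_1(n)$ large. Then $E\supset E_0+\B_{1/R}$, so $w$ is supported in $x_0+E$. The tail bound
in Lemma \ref{wolff} gives
\[
\int e^{2|x-x_0|_E}d(\mu_k*\eta)\le C\|\mu_k\|.
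\]
The same bound holds for $\mu_k$, because $\B_{1/R}\subset E$.
\end{proof}

We now include the lower order terms. From here to the end of Section \ref{sec4}, all pairs
$(|\alpha|,s_\alpha)$ that occur are admissible. The smallness assumption will be
\begin{equation}\label{small}
\|g-I\|_{C^{4m}(\B_5)}\le\delta,\qquad \|V_\alpha\|_{L^{s_\alpha}(\B_5)}\le\delta .
\end{equation}

\begin{theorem}\label{carlV}
For each $0<\eps\le\eps_0$ there are $\delta>0$ and $C$ with the following property. Assume
\eqref{small}. Let $U\in H^{2m}$ be supported in $\mathcal K$, and put
$h=L^mU+\sum V_\alpha D^\alpha U$. For every $\tau\ge\tau_0$ there is a vector $k$ with
$|k|\le\eps\tau$ such that
\[
\|e^{\tau\psi+k\cdot x}U\|_{L^2}\le C\|e^{\tau\psi+k\cdot x}h\|_{L^2}.
\]
\end{theorem}

\begin{proof}
By the last assertion of Theorem \ref{carl}, we may assume $L^mU\ne0$. Apply Lemma \ref{select}
with $R=\eps\tau$ and
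\[
d\mu=e^{2\tau\psi}|L^mU|^2dx,\qquad
d\nu=\sum_{s_\alpha<\infty}|V_\alpha/\delta|^{s_\alpha}1_{\B_5}\,dx .
\]
Denote the resulting vector by $2k$. Put $\varphi=\tau\psi+k\cdot x$ and $f=e^\varphi L^mU$.
Then
\[
\|f\|_{L^2}\le C\|w^{1/2}f\|_{L^2},\qquad \|e^{|x-x_0|_E}f\|_{L^2}\le C\|f\|_{L^2}.
\]
Since $\|\nu\|\le C$ and $w^{s_\alpha/2}\le w$, we also have
\[
\|w^{1/2}V_\alpha\|_{L^{s_\alpha}(\B_5)}\le C\delta\,(\tau^n|E|)^{-1/s_\alpha}.
\]
This is trivially true when $s_\alpha=\infty$. In H\"older's inequality, the volume factor here
cancels the one in \eqref{main}. Hence
\[
\|w^{1/2}V_\alpha e^\varphi D^\alpha U\|_{L^2}\le C\delta\|f\|_{L^2}.
\]
It follows that $\|f\|_{L^2}\le C\delta\|f\|_{L^2}+C\|e^\varphi h\|_{L^2}$. We absorb the first
term and use the last assertion of Theorem \ref{carl}.
\end{proof}

\section{Proof of Carleman estimates}\label{sec3}

We first use the classical $L^2$ estimate to freeze the coefficients on cubes of side comparable
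to $\tau^{-1/2}$. Then we prove a version of \eqref{main} for constant coefficients and linear
weights.

Let $Q$ range over the cubes of side $2\tau^{-1/2}$ that are centered at points of
$\tau^{-1/2}\mathbb Z^n$ and meet $\mathcal K$. Choose $\chi_Q\in C_0^\infty(Q)$ with
$\sum\chi_Q=1$ on $\mathcal K$ and $|D^\alpha\chi_Q|\le C_\alpha\tau^{|\alpha|/2}$. Let $L_Q$ be
the principal part of $L$, frozen at the center of $Q$.

\begin{lemma}\label{freeze}
Let $\eps_0$ and $\delta_0$ be small, $\tau$ large, and $\phi=\tau\psi+k'\cdot x$ with
$|k'|\le2\eps_0\tau$. For $U\in H^{2m}$ supported in $\mathcal K$,
\[
\|e^\phi U\|_{L^2}^2+\sum_Q\|e^\phi L_Q^m(\chi_QU)\|_{L^2}^2\le C\|e^\phi L^mU\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Write $[v]_\sigma=\sum_{|\alpha|\le\sigma}\tau^{-|\alpha|}\|e^\phi D^\alpha v\|_{L^2}$. If
$\xi\perp\nabla\psi$ and $|\xi|=|\nabla\psi|$, then
\[
\psi''(\nabla\psi,\nabla\psi)+\psi''(\xi,\xi)=\beta^2|x|^{-\beta-2}|\nabla\psi|^2>0 .
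\]
This is H\"ormander's pseudoconvexity condition for $\lap$ and $\psi$. It persists for $L$ and
$\phi/\tau$ when $\eps_0$ and $\delta_0$ are small. The classical Carleman estimate
\cite[Theorem 8.3.1]{H63} therefore gives $\tau^{3/2}[v]_2\le C[Lv]_0$ for $v$ supported in
$\mathcal K$, with a uniform constant.

Apply this estimate to the derivatives of $v$ up to order $\sigma\le 2m-2$. The commutators
contribute at most $C\tau[v]_{\sigma+1}$ and are absorbed. Thus
$\tau^{3/2}[v]_{\sigma+2}\le C[Lv]_\sigma$. By iteration,
\begin{equation}\label{iter}
\tau^{3(m-l)/2}[L^lU]_{2(m-l)}\le C[L^mU]_0,\qquad 0\le l\le m .
\end{equation}
The case $l=0$ bounds $\|e^\phi U\|_{L^2}$.

Let $\mathcal A_r$ be the class of operators
$\sum_{|\alpha|\le r}a_\alpha\tau^{-|\alpha|}D^\alpha$ with
$|D^{\alpha'}a_\alpha|\le C\tau^{|\alpha'|/2}$ on $Q$. Only finitely many derivatives will be
used. We have $L_Q-L\in\tau^{3/2}\mathcal A_2$, and $[L,A]\in\tau^{3/2}\mathcal A_{r+2}$ for
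$A\in\mathcal A_r$. Hence
\[
L_QA-AL\in\tau^{3/2}\mathcal A_{r+2}\quad\text{for }A\in\mathcal A_r .
\]
Starting from $\chi_Q\in\mathcal A_0$ and using this $m$ times, we find
\[
L_Q^m(\chi_QU)=\sum_{l=0}^m\tau^{3(m-l)/2}A_lL^lU,\qquad A_l\in\mathcal A_{2(m-l)},
\]
where the coefficients of $A_l$ are supported in $Q$. The cubes have bounded overlap, so the
lemma follows from \eqref{iter}.
\end{proof}

\begin{lemma}\label{const}
Let $\zeta\in\R^n$ satisfy $c_0\tau\le|\zeta|\le\tau/c_0$, and put
$p(\xi)=(\xi+i\zeta)\cdot(\xi+i\zeta)$. Let $F$ be a centered ellipsoid with
$\B_{c_0/\tau}\subset F\subset\B_{\tau^{-1/2}/c_0}$. If $(|\alpha|,s)$ is admissible and
$\frac1q=\frac12-\frac1s$, then
\[
\|(D+i\zeta)^\alpha v\|_{L^q}\le C(\tau^n|F|)^{1/s}\big\|e^{|x|_F/\sqrt n}\,p(D)^mv\big\|_{L^2}
\]
for all $v\in H^{2m}$ of compact support. Here $\tau\ge1$ and $C=C(n,m,s,c_0)$.
\end{lemma}

\begin{proof}
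Let $j=|\alpha|$ and $f=p(D)^mv$, and denote the norm on the right by $G$. Let
$\rho_1,\dots,\rho_n$ be the semi-axes of $F$. In coordinates along these axes, set
\[
\mathcal B=\Big\{\theta\in\C^n:\ \sum\rho_i^2|\theta_i|^2\le\frac1n\Big\},\qquad
\tilde p(\xi)=\sup_{\theta\in\mathcal B}|p(\xi+\theta)| .
\]

\emph{Step 1.} We use the argument behind H\"ormander's construction of fundamental solutions
\cite[Section 7.3]{H83}. The function $\log|\hat v|$ is plurisubharmonic, so
$\log|\hat v(\xi)|$ is at most its average over $\xi+\mathcal B$. For polynomials of bounded
degree, the average of the logarithm of the modulus over a complex ball is at least its supremum
minus a constant. This statement is invariant under linear maps, so it applies to $\mathcal B$.
By Jensen's inequality,
\[
\tilde p(\xi)^{2m}|\hat v(\xi)|^2\le\frac C{|\mathcal B|}\int_{\mathcal B}
|\hat f(\xi+\theta)|^2d\theta .
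\]
For $\theta\in\mathcal B$ we have $|\theta\cdot x|\le|x|_F/\sqrt n$. Integrating in $\xi$ and
using Plancherel's theorem, we obtain
\begin{equation}\label{step1}
\|\tilde p^{\,m}\hat v\|_{L^2}\le CG .
\end{equation}

\emph{Step 2.} We claim that
\begin{equation}\label{step2}
\tau^j\|\tilde p^{\,-m}\|_{L^s(|\xi|\le2|\zeta|)}\le C(\tau^n|F|)^{1/s}.
\end{equation}
Rotate so that $\zeta=|\zeta|e_1$, and write $\xi=(\xi_1,\varrho\omega)$ with
$\omega\in S^{n-2}\subset e_1^\perp$. Put
\[
d=|\xi_1|+\big|\varrho-|\zeta|\big|,\qquad a(\omega)=\big(|e_1|_F+|\omega|_F\big)^{-1}.
\]
The assumption on $F$ gives $c\tau^{-1}\le a(\omega)\le C\tau^{-1/2}$.

For $|\xi|\le2|\zeta|$ we have $\tilde p\ge|p|\ge c\tau d$. Cauchy's inequality gives
\[
\tilde p(\xi)\ge\sup_{\theta\in\mathcal B}|\theta\cdot\nabla p(\xi)|
\ge c\big(|\xi|_F+|\zeta|_F\big).
\]
Also $|\xi|_F\ge|\zeta||\omega|_F-C\tau d$, since $|\cdot|_F\le C\tau|\cdot|$. Together these
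bounds yield
\[
\tilde p(\xi)\ge c\tau\big(d+a(\omega)^{-1}\big).
\]
If $s=\infty$, then $\tilde p\ge c\tau^{3/2}$, and \eqref{step2} follows from $j\le3m/2$.

Let $s<\infty$. Since $ms>2$, integration in $\xi_1$ and $\varrho$ gives
\[
\int_{|\xi|\le2|\zeta|}\tilde p^{\,-ms}d\xi\le C\tau^{n-2-ms}\int_{S^{n-2}}a^{ms-2}d\omega .
\]
By the two bounds on $a$,
\[
a^{ms-2}\le Ca^n\max\{\tau^{n+2-ms},\ \tau^{(n+2-ms)/2}\}.
\]
The ellipsoid $F$ contains the double cone over $F\cap e_1^\perp$ with vertices
$\pm e_1/|e_1|_F$. Therefore
\[
\int_{S^{n-2}}a^nd\omega\le\frac1{|e_1|_F}\int_{S^{n-2}}|\omega|_F^{1-n}d\omega
=\frac{(n-1)\operatorname{vol}_{n-1}(F\cap e_1^\perp)}{|e_1|_F}\le C|F| .
\]
Combining the last three inequalities, we get
\[
\tau^{js}\int_{|\xi|\le2|\zeta|}\tilde p^{\,-ms}d\xi\le C\tau^n|F|\,
\max\big\{\tau^{\,n-(2m-j)s},\ \tau^{(n-2-(3m-2j)s)/2}\big\}.
\]
The two exponents are nonpositive precisely by \eqref{S} and \eqref{K}. This proves
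\eqref{step2}.

\emph{Step 3.} Write $v=v_1+v_2$, where $\hat v_1$ is the restriction of $\hat v$ to
$\{|\xi|\le2|\zeta|\}$. We have $\frac1{q'}=\frac12+\frac1s$. The Hausdorff--Young and H\"older
inequalities, together with \eqref{step1} and \eqref{step2}, give
\[
\|(D+i\zeta)^\alpha v_1\|_{L^q}\le C(\tau^n|F|)^{1/s}G .
\]
On the support of $\hat v_2$ we have $\tilde p\ge|p|\ge c|\xi|^2$. Since $s>2$, the embedding
$\dot H^{n/s}\subset L^q$ holds. By \eqref{step1} and \eqref{S},
\[
\|(D+i\zeta)^\alpha v_2\|_{L^q}\le C\big\||\xi|^{j+n/s}\hat v_2\big\|_{L^2}
\le C\tau^{j+n/s-2m}G\le CG .
\]
As $\tau^n|F|\ge c$, the lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{carl}]
The last assertion is contained in Lemma \ref{freeze}. Let $r_i$ be the semi-axes of $E$, let
$e_i'$ be their directions, and put $\theta_i=e_i'/r_i$. Then $|\theta_i|\le\eps_0\tau$ and
\[
|x|_E/\sqrt n\le\max_i|\theta_i\cdot x|\le|x|_E .
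\]
Apply Lemma \ref{freeze} with the $2n$ vectors $k'=k\pm\theta_i$. Multiply each inequality by
$e^{\mp2\theta_i\cdot x_0}$ and add them. This gives
\begin{equation}\label{sumG}
\sum_QG_Q^2\le C\|e^{|x-x_0|_E}e^\varphi L^mU\|_{L^2}^2,\qquad
G_Q:=\|e^{|x-x_0|_E/\sqrt n}e^\varphi L_Q^m(\chi_QU)\|_{L^2}.
\end{equation}

Let $F\subset E$ be the ellipsoid with the same axes as $E$ and with semi-axes
$\min\{r_i,\tau^{-1/2}\}$. Suppose that $Q$ contains a point $y\in x_0+E$, and put
$\zeta=\nabla\varphi(y)$. Then $|\zeta|$ is comparable to $\tau$ if $\eps_0$ is small. On $Q$ we
have
\[
\varphi(x)=\varphi(y)+\zeta\cdot(x-y)+O(1),\qquad |x-y|_F\le|x-x_0|_E+C .
\]
Translate $y$ to the origin and make a linear change of variables that turns $L_Q$ into $\lap$.
Lemma \ref{const}, applied to $v=e^{\varphi(y)+\zeta\cdot(x-y)}\chi_QU$, then gives
\[
\|e^\varphi D^\alpha(\chi_QU)\|_{L^q}\le C(\tau^n|E|)^{1/s}G_Q .
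\]
The cubes have bounded overlap and $q\ge2$. Summing over the cubes that meet $x_0+E$ and using
\eqref{sumG}, we arrive at \eqref{main}.
\end{proof}

\section{Vanishing order}\label{sec4}

We begin with a Caccioppoli inequality and a three-ball inequality. Admissibility and the
Sobolev embedding give
\begin{equation}\label{sob}
\|V_\alpha D^\alpha v\|_{L^2(\B_b)}\le C\|V_\alpha\|_{L^{s_\alpha}(\B_b)}\|v\|_{H^{2m}(\B_b)},
\qquad \tfrac12\le b\le5 .
\end{equation}

\begin{lemma}\label{cacc}
Let $u$ solve \eqref{goal} in $\B_5$, and assume \eqref{small} with $\delta$ small. For
$\frac12\le a<b<5$,
\[
\|u\|_{H^{2m}(\B_a)}\le C(a,b)\|u\|_{L^2(\B_b)} .
\]
\end{lemma}

\begin{proof}
For $a\le a'<b'\le b$, the interior elliptic estimate for $L^m$ and \eqref{sob} give
\[
\|u\|_{H^{2m}(\B_{a'})}\le C\delta\|u\|_{H^{2m}(\B_{b'})}+C(b'-a')^{-2m}\|u\|_{L^2(\B_b)} .
\]
Iterate with the radii $b-2^{-i}(b-a)$, $i\ge0$. The resulting series converges when
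$C\delta<2^{-2m-1}$.
\end{proof}

The exponent in the next inequality can be taken arbitrarily close to the value $\frac12$ in
Hadamard's theorem.

\begin{lemma}\label{three}
Let $\gamma>0$ and $\vartheta=(1+2^\gamma)^{-1}$. There are $\delta>0$ and $C$ such that, under
\eqref{small}, every solution of \eqref{goal} in $\B_5$ satisfies
\[
\|u\|_{L^2(\B_2)}\le C\|u\|_{L^2(\B_1)}^{\vartheta}\|u\|_{L^2(\B_4)}^{1-\vartheta}.
\]
\end{lemma}

\begin{proof}
Take $\beta=\gamma/2$. For small $\eps>0$, put
\[
a=(1-2\eps)^{-\beta}-2^{-\beta}+8\eps,\qquad b=2^{-\beta}-(4-2\eps)^{-\beta}-8\eps .
\]
As $\eps\to0$ we have $a/b\to2^\beta$. Fix $\eps\le\eps_0$ so small that $0<a\le2^\gamma b$.

Let $\chi$ be a cutoff supported in $\{1-2\eps\le|x|\le4-\eps\}$ and equal to one on
$\{1-\eps\le|x|\le4-2\eps\}$. Apply Theorem \ref{carlV} to $U=\chi u$. The function $h$ is
supported in the two shells where $\chi$ is not constant. By the Sobolev embedding and Lemma
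\ref{cacc}, its $L^2$ norm is at most $C\|u\|_{L^2(\B_1)}$ on the inner shell and at most
$C\|u\|_{L^2(\B_4)}$ on the outer shell. Since $|k\cdot x|\le4\eps\tau$ on $\mathcal K$, we
obtain
\[
\|u\|_{L^2(\B_2)}\le Ce^{2^\gamma b\tau}\|u\|_{L^2(\B_1)}+Ce^{-b\tau}\|u\|_{L^2(\B_4)}
\]
for $\tau\ge\tau_0$. After enlarging $C$, this holds for all $\tau\ge0$. Choose $\tau$ to make
the two terms equal, or let $\tau\to\infty$ if $u=0$ in $\B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
After an affine change of variables, $x_0=0$ and $g(0)=I$. The function $u(rx)$ solves an
equation of the form \eqref{goal}, with metric $g(rx)$ and coefficients
$r^{2m-|\alpha|}V_\alpha(rx)$. The $L^{s_\alpha}(\B_5)$ norm of such a coefficient is
\[
r^{2m-|\alpha|-n/s_\alpha}\|V_\alpha\|_{L^{s_\alpha}(\B_{5r})}.
\]
This tends to zero as $r\to0$, also when equality holds in \eqref{S}, since then
$s_\alpha<\infty$. Hence \eqref{small} holds for all $r\le r_0$. The radius $r_0$ and the change
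of variables are uniform for $x_0$ in compact subsets of $\Omega$.

Case I): If $u$ vanishes near $x_0$, repeated use of Lemma \ref{three} shows that it vanishes in
$\B_{r_0}$. So the open set of points near which $u$ vanishes is also closed in $\Omega$. Since
$u\not\equiv0$, this set is empty. We may therefore define
\[
\mathcal N(r)=\log\big(\|u\|_{L^2(\B_{2r})}/\|u\|_{L^2(\B_r)}\big).
\]
Lemma \ref{three} says that $\mathcal N(r)\le2^\gamma\mathcal N(2r)+C$ for $r\le r_0$. Thus
$\mathcal N(2^{-i}r_0)\le C2^{i\gamma}$. Summing over $i$ gives the asserted lower bound.

Case II): Suppose that $u$ vanishes to infinite order at the origin. We show that it then
violates Case I. Let $\sigma\in(0,1]$ be a lower bound for the numbers
$2m-|\alpha|-n/s_\alpha$. Write $\|\cdot\|_*$ for the norm of $L^2(|x|^{-n}dx)$, and set
\[
X(U)=\sum_{|\alpha|\le2m}\big\||x|^{|\alpha|-\tau}D^\alpha U\big\|_* .
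\]
For large $\tau\in\mathbb N+\frac12$ and $U\in C_0^\infty(\R^n\setminus\{0\})$, we have
\begin{equation}\label{crude}
X(U)\le C\tau^{2m}\big\||x|^{2m-\tau}\lap^mU\big\|_* .
\end{equation}
Indeed, let $t=\log|x|$. On spherical harmonics of degree $l$,
\[
|x|^{2m}\lap^m=\prod_{i=0}^{m-1}(\partial_t-2i-l)(\partial_t-2i+l+n-2).
\]
Conjugate by $e^{\tau t}$ and take the Fourier transform in $t$, with dual variable $\lambda$.
Each factor has modulus at least $\frac12$, and hence at least $c(\tau+|\lambda|+l)/\tau$. Now
\eqref{crude} follows from Plancherel's theorem.

Let $U$ be supported in $\B_{2r}$. Apply the Sobolev embedding to $|x|^{-\tau}D^\alpha U$ on
each dyadic annulus. A derivative falling on the weight costs a factor $\tau$. Using also
$g-I=O(|x|)$, we get
\[
\Big\||x|^{2m-\tau}\Big(L^m-\lap^m+\sum V_\alpha D^\alpha\Big)U\Big\|_*
\le Cr^\sigma\tau^{2m}X(U).
\]
Choose $\tau\in\mathbb N+\frac12$ within distance one of $r^{-\sigma/(5m)}$. For small $r$ we
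can then absorb this term in \eqref{crude}, so that
\[
X(U)\le C\tau^{2m}\Big\||x|^{2m-\tau}\Big(L^m+\sum V_\alpha D^\alpha\Big)U\Big\|_* .
\]

By the rescaled Lemma \ref{cacc}, the derivatives of $u$ up to order $2m$ also vanish to
infinite order. So by approximation we may take $U=\chi(x/r)u$, where $\chi\in C_0^\infty(\B_2)$
equals one on $\B_1$. The function on the right is then supported in $\{r\le|x|\le2r\}$. By
Lemma \ref{cacc} again,
\[
\big\||x|^{-\tau}\chi(x/r)u\big\|_*\le C\tau^{2m}r^{-\tau-n/2}\|u\|_{L^2(\B_{4r})}.
\]
Hence $\|u\|_{L^2(\B_{r/2})}\le C\tau^{2m}2^{-\tau}$ for all small $r$. This contradicts Case I
with $\gamma<\sigma/(5m)$.
\end{proof}

\section{Failure of unique continuation}\label{sec5}

In this section we prove Theorem \ref{neg}. Write $x=(t,x')$ with $t\in\R$. Let $\ee\in\C^n$
satisfy $\ee\cdot\ee=0$ and $\operatorname{Re}\ee=e_1$. The plane waves $e^{\lambda\ee\cdot x}$
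are then harmonic, with modulus $e^{\lambda t}$. Put $\lambda_l=2^l$ and $T_l=l^{-2}$.

\begin{lemma}\label{glue}
Suppose that for all large $l$ there is a smooth function $u_l$ on the slab $\{-6T_l\le t\le0\}$
with the following properties.
\begin{enumerate}
\item[(a)] Near $t=0$, $u_l=e^{\lambda_l\ee\cdot x}$. Near $t=-6T_l$, $u_l$ is a nonzero multiple
of $e^{2\lambda_l\ee\cdot x}$, and $|u_l|\le e^{-\lambda_lT_l}$ at $t=-6T_l$.
\item[(b)] $|D^\alpha u_l|\le C_\alpha\lambda_l^{C_\alpha}$ for every $\alpha$.
\item[(c)] $|\lap^mu_l|\le W_l|\nabla^ju_l|$, where the $L^s$ norm of $W_l$ over the part of the
slab in any unit cube is at most $C\lambda_l^{-c}$.
\end{enumerate}
Then there are $u$ and $V_\alpha$ as in Theorem \ref{neg}. They depend only on the functions
$u_l$ and on $m$ and $j$.
\end{lemma}

\begin{proof}
Since $\sum T_l<\infty$, we can translate the slabs in $t$ so that they are consecutive and
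accumulate at $t=0$ from the right. By (a), constant multiples of the translated functions $u_l$
fit together. Continue the result by a plane wave for large $t$, and by zero for $t\le0$.

The multiple of $u_l$ has a coefficient of modulus at most $e^{-\lambda_{l-1}T_{l-1}}$. So by (b)
the resulting function $u$ is smooth. For $|\alpha|=j$, put
\[
V_\alpha=-\lap^mu\;\overline{D^\alpha u}\Big/\sum_{|\alpha'|=j}|D^{\alpha'}u|^2
\]
where $\lap^mu\ne0$, and $V_\alpha=0$ elsewhere. By (c), $V_\alpha\in L^s_{loc}$.
\end{proof}

\subsection{The case where \eqref{S} fails}
Here $(2m-j)s<n$, so $s<\infty$ and $j>2m-n$. Take $\ee=(1,i,0,\dots,0)$ and work with functions
that are $2\pi$-periodic in $x'$. Let $U_0$ be smooth, equal to $e^{\ee\cdot x}$ for $t\ge1$ and
to $e^{2\ee\cdot x}$ for $t\le-1$.

The solutions of $\lap^mv=0$ that involve only frequencies $\xi\in\mathbb Z^{n-1}$ with
$|\xi|\le3$ form a finite-dimensional space of analytic functions. Its dual is spanned by
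evaluations at points of $\{|t|<1\}$. So there is a finite sum $\sum c_i\delta_{x_i}$, with
$c_i\ne0$ and distinct points $x_i$ in this slab, that has the same integrals against this space
as $\lap^mU_0$.

We solve $\lap^mR=\sum c_i\delta_{x_i}-\lap^mU_0$ by Fourier series in $x'$. For $|\xi|\le3$,
the moment conditions give a solution with compact support in $t$. For $|\xi|>3$ we take the
decaying solution. Then $R$ and all its derivatives are $O(e^{-3|t|})$ for $|t|\ge2$.

Let $\mathcal E$ be the standard radial fundamental solution of $\lap^m$. Near $x_i$, the
function $U_0+R$ is the sum of $c_i\mathcal E(x-x_i)$ and a smooth polyharmonic function. Since
$j>2m-n$, the tensor $\nabla^j\mathcal E$ is homogeneous of degree $2m-n-j<0$. By rotational
symmetry, it vanishes nowhere.

Choose real radial cutoffs $\chi_1$ and $\chi_2$ as follows. The first vanishes near $0$ and
equals one outside $\B_{1/2}$. The second equals one on $\B_{1/2}$ and is supported in $\B_1$.
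The smooth function
\[
\mathcal E_1=\chi_1\mathcal E+i\chi_2t^j
\]
agrees with $\mathcal E$ outside $\B_1$. Moreover $\nabla^j\mathcal E_1$ vanishes nowhere, as one
sees from its imaginary part in $\B_{1/2}$ and from its real part elsewhere.

For small $r$, replace each singularity $\mathcal E(x-x_i)$ by
\[
\mathcal E(x-x_i)+r^{2m-n}(\mathcal E_1-\mathcal E)\big((x-x_i)/r\big).
\]
This equals $r^{2m-n}\mathcal E_1((x-x_i)/r)$ up to a polynomial of degree less than $j$. Next,
with $\Lambda=3\lambda_lT_l$, cut $R$ off in the region $\Lambda/2\le|t|\le3\Lambda/4$. Call the
resulting smooth function $U$. It is polyharmonic except in two kinds of regions:
\begin{itemize}
\item In $\B_r(x_i)$ we have $|\lap^mU|\le Cr^{-n}$ and $|\nabla^jU|\ge cr^{2m-n-j}$.
\item In the cutoff region we have $|\lap^mU|\le Ce^{-3|t|}$ and $|\nabla^jU|\ge ce^{-2|t|}$.
\end{itemize}

Put $u_l(x)=e^{-\Lambda}U(\lambda_lx+\Lambda e_1)$ and $r=\lambda_l^{-A}$, with $A$ large and
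fixed. Properties (a) and (b) hold. A unit cube meets at most $C\lambda_l^{n-1}$ of the rescaled
balls. So over such a cube,
\[
\int W_l^s\le C\lambda_l^{n-1}(r/\lambda_l)^{n-(2m-j)s}+C\big(\lambda_l^{2m}e^{-\Lambda/2}\big)^s
\le C\lambda_l^{-1}.
\]
This is (c), and Lemma \ref{glue} applies.

\subsection{The case where \eqref{S} holds and \eqref{K} fails}
Now $3m-2j<(n-2)/s\le2m-j$. Hence $m<j\le2m-1$, and so $j\ge3$. Write $x=(t,y,z)$ with
$z\in\R^{n-2}$, and take $\ee=(1,i/\sqrt2,i/\sqrt2,0,\dots,0)$.

We need a lattice $\Gamma\subset\R^{n-2}$ whose Delaunay cells are simplices, for instance a
multiple of the lattice $A^*_{n-2}$ \cite[Chapter 4]{CS}. This means that the lattice points
nearest to any given point are affinely independent. Scale $\Gamma$ so that its covering radius
is at most $\frac14$. For large $K$, set
\[
d=K^{-1/4},\qquad \rho=K^{-3/4}\log K,\qquad H=(\log K)^2,\qquad
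\mathcal T=\{x:\operatorname{dist}(z,d\Gamma)\le3\rho\}.
\]

\begin{lemma}\label{block}
For large $K$ there is a smooth function $U$ on $\{-6\le t\le0\}$ with the following properties.
It equals $P_+=e^{2K\ee\cdot x+3K/2}$ near $t=0$, and $P_-=e^{4K\ee\cdot x+15K/2}$ near $t=-6$.
It satisfies $|D^\alpha U|\le C_\alpha K^{C_\alpha}e^{3K/2}$ for every $\alpha$, and
\begin{equation}\label{blockest}
|\lap^mU|\le C\big(K^{3m/2-j}(\log K)^{2m}1_{\mathcal T}+K^{-1}\big)|\nabla^jU| .
\end{equation}
\end{lemma}

\begin{proof}
Put $\varphi(t)=-Kt^2/2$. For $-6\le t\le-\frac14$ we attach two kinds of waves to each
$b\in d\Gamma$. Let $r=|z-b|$ and $\omega=(z-b)/r$.

\emph{Step 1: outer waves.} These oscillate in $r$ and are nearly harmonic. Let
\[
w=t+i(r-d),\qquad \mathcal F(w)=e^{-Kw^2/2},\qquad \sigma=\frac{n-3}2,\qquad J=8m+4 .
\]
For holomorphic $f$ and $l\ge0$,
\[
\lap\big(r^{-\sigma-l}f(w)\big)=\big(l(l+1)-\sigma(\sigma-1)\big)r^{-\sigma-l-2}f(w)
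-2il\,r^{-\sigma-l-1}f'(w).
\]
Define $c_0=1$ and $2i(l+1)c_{l+1}=(l(l+1)-\sigma(\sigma-1))c_l$, and put
\[
Y_b=K^{-J}\sum_{l=0}^Jc_l\,r^{-\sigma-l}\mathcal F^{(J-l)}(w).
\]
The sum for $\lap Y_b$ telescopes to a constant times $K^{-J}r^{-\sigma-J-2}\mathcal F(w)$.

On $\rho/4\le r\le d$ we have $Kr\ge K^{1/4}$, and $|w|$ is comparable to $1$. Therefore $|Y_b|$
is comparable there to $r^{-\sigma}\exp(\varphi+K(d-r)^2/2)$. Moreover,
\begin{equation}\label{outer}
|\lap^mY_b|\le CK^{-1}|Y_b|,\qquad
\partial^\alpha Y_b=(K|t|)^{|\alpha|}\big((1,0,i\omega)^\alpha+O(K^{-1/4})\big)Y_b .
\end{equation}
Let $\chi_1(r)$ be a cutoff at the scales $\rho$ and $d$, equal to one on $[\rho/2,d/2]$ and
supported in $(\rho/4,3d/4)$.

\emph{Step 2: inner waves.} These oscillate in $y$ and are supported in $\mathcal T$. Let
$\chi\in C_0^\infty(-1,1)$ equal one on $[-\frac12,\frac12]$. Let $\chi_2\in C_0^\infty(-3,3)$
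equal one on $[-2,2]$. All cutoffs take values in $[0,1]$. For integers $h$ put
$t_h=h/\sqrt K$, and define
\begin{gather*}
B_b=\exp\big(\varphi(t)+Kd^2/2+H(1-r^2/\rho^2)\big),\\
Z_{b,h}=B_b\,\chi_2(r/\rho)\,\chi\big(\sqrt K(t-t_h)\big)\,e^{i(-1)^hK|t_h|y}.
\end{gather*}
At most two indices $h$ are present at any point. If there are two, they have opposite parity.
For $r\le2\rho$ we have $\max_h|Z_{b,h}|=B_b$.

Conjugation by $e^{\varphi\pm iKt_hy}$ turns $\lap$, acting on functions of $(t,z)$, into
\[
\partial_t^2-2Kt\partial_t-K+K^2(t^2-t_h^2)+\lap_z .
\]
On the support of $Z_{b,h}$ we have $|t-t_h|\le K^{-1/2}$. A $t$-derivative of the remaining
amplitude costs a factor $K^{1/2}$, and a $z$-derivative costs $H/\rho=K^{3/4}\log K$. Hence
\begin{equation}\label{inner}
\begin{gathered}
|\lap^mZ_{b,h}|\le CK^{3m/2}(\log K)^{2m}B_b,\\
\partial^\alpha Z_{b,h}=(K|t|)^{|\alpha|}\big((1,(-1)^hi,0)^\alpha Z_{b,h}
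+O(K^{-1/4}\log K)B_b\big).
\end{gathered}
\end{equation}

\emph{Step 3: the sum.} Choose fixed cutoffs in $t$ as follows.
\begin{itemize}
\item $\eta_-=1$ for $t\le-\frac92$, and $\eta_-=0$ for $t\ge-4$.
\item $\eta_+=0$ for $t\le-2$, and $\eta_+=1$ for $t\ge-\frac32$.
\item $\eta_0=1$ on $[-\frac{11}2,-\frac12]$, and $\eta_0$ is supported in $(-6,-\frac14)$.
\end{itemize}
Define
\[
U=\eta_-P_-+\eta_+P_++\eta_0\sum_b\Big(\chi_1Y_b+\sum_hZ_{b,h}\Big).
\]
The boundary values and the bounds on $D^\alpha U$ are clear. A bounded number of terms is
present at each point. Let $\mathcal M(x)$ be the largest of their moduli. We call a term
negligible at $x$ if its derivatives of order at most $2m$ are $O(K^{-A})\mathcal M(x)$ for
every $A$. We now check that each term is negligible wherever one of its factors
$\eta_\pm,\eta_0,\chi_1,\chi_2$ is not locally constant.

Let $r_0=\operatorname{dist}(z,d\Gamma)\le d/4$. Note that $Kd\rho=\log K$, and that $e^{H}$
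exceeds every power of $K$. We have the following comparisons.
\begin{itemize}
\item For $\rho/4\le r\le\rho/2$, $|Y_b|\le e^{-H/2}B_b$.
\item For $2\rho\le r\le3\rho$, $B_b\le e^{-2H}|Y_b|$.
\item The largest term in the sum over $b$ has modulus $\exp(\varphi+K(d-r_0)^2/2+O(H))$.
\item For any fixed $c_1\in(0,\frac14)$, an outer wave with $r\ge r_0+c_1d$ is smaller than this
by a factor $e^{-c\sqrt K}$.
\end{itemize}
These deal with $\chi_1$ and $\chi_2$. They also show that the largest term in the sum over $b$
has modulus $\exp(\varphi+O(\sqrt K))$. On the other hand,
\[
\log|P_-|-\varphi=\tfrac K2\big((t+4)^2-1\big),\qquad
\log|P_+|-\varphi=\tfrac K2\big((t+2)^2-1\big).
\]
These quantities are at most $-\frac38K$ where $\eta_-$, respectively $\eta_+$, varies. The first
is at least $\frac58K$ on $[-6,-\frac{11}2]$, and the second is at least $\frac58K$ on
$[-\frac12,-\frac14]$. This deals with $\eta_\pm$ and $\eta_0$.

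It now follows from \eqref{outer} and \eqref{inner} that
\begin{equation}\label{upper}
|\lap^mU|\le C\big(K^{3m/2}(\log K)^{2m}1_{\mathcal T}+K^{-1}\big)\mathcal M .
\end{equation}

\emph{Step 4: no cancellation.} It remains to prove that $|\nabla^jU|\ge cK^j\mathcal M$. By
\eqref{outer}, \eqref{inner} and Step 3, for $|\alpha|=j$ we have
\[
\partial^\alpha U=\sum_\iota(\kappa_\iota\mathbf v_\iota)^\alpha U_\iota+o(K^j\mathcal M).
\]
The sum runs over the non-negligible terms $U_\iota$. Each $\kappa_\iota$ is comparable to $K$,
and each $\mathbf v_\iota$ is one of the vectors $\ee$, $(1,\pm i,0)$, $(1,0,i\omega)$. At most
one plane wave is present.

In $\mathcal T$ there are at most four such terms, provided $c_1$ is small. The $y$-components of
their vectors are distinct elements of $\{i/\sqrt2,\,i,\,-i,\,0\}$. Since $j\ge3$, we can use the
derivatives $\partial_t^{j-l}\partial_y^lU$, $0\le l\le3$. The Vandermonde determinant gives the
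lower bound.

Outside $\mathcal T$ we have only the plane wave and the outer waves with $r<r_0+c_1d$. The
lattice points nearest to $z$ are affinely independent and equidistant from $z$. So their vectors
$(1,0,i\omega)$ are linearly independent. By periodicity and compactness, this independence is
uniform over all points $b$ with $r<r_0+c_1d$, if $c_1=c_1(\Gamma)$ is small. The vector $\ee$ is
independent of these vectors, because its $y$-component is not zero. The derivatives
$\partial_t^{j-1}\nabla U$ then give the lower bound.

Together with \eqref{upper}, this proves \eqref{blockest}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{neg}]
Take $K=\lambda_lT_l/2$ in Lemma \ref{block}, and put $u_l(x)=e^{-3K/2}U(x/T_l)$. At $t=-6T_l$ we
have $|u_l|=e^{-18K}$. So (a) and (b) of Lemma \ref{glue} hold.

The set $\mathcal T$ is periodic, with density
\[
C(\rho/d)^{n-2}=C(K^{-1/2}\log K)^{n-2}.
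\]
The rescaling multiplies the bound \eqref{blockest} by $T_l^{j-2m}$, which is a power of $l$.
Hence, over any unit cube,
\[
\|W_l\|_{L^s}\le Cl^{C}\Big(K^{\frac12\left(3m-2j-\frac{n-2}s\right)}+K^{-1}\Big).
\]
The first exponent is negative because \eqref{K} fails. Since $K=2^{l-1}l^{-2}$, property (c)
holds, and Lemma \ref{glue} applies.

Finally, the functions $u_l$ do not depend on $s$. If $m$ is even and $j=3m/2$, then $j\ge3$ and
the exponent is negative for every $s<\infty$. This gives the last assertion of the theorem.
\end{proof}

\end{document}
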